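\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\ul}{{\mathcal L}}
\newcommand{\us}{{\mathcal S}}
\newcommand{\conf}{{\mathcal C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Every Compact Algebraic Set is the Configuration Space of a Linkage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14P05; Secondary 52C25, 55R80, 70B15}

\begin{abstract}
We show that for each $n\ge 2$, every compact real algebraic set is biregularly
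isomorphic to the whole configuration space of a linkage of rigid rods in $\R^n$.
The theorems of Kapovich--Millson and King give a finite number of copies of the set.
It is enough to fix $\lfloor n/2\rfloor+2$ vertices, and this number is optimal.
If the set must be traced by vertices of the linkage in its given coordinates,
then two copies always suffice and one copy may be impossible.
We also determine which closed manifolds are moduli spaces of planar linkages
without collinear realizations.
\end{abstract}

\maketitle

\section{Linkages}

Think of a collection of rods hinged together at their ends, with a few of the hinges
nailed down. The possible positions of this device form a real algebraic set, and one
would like to know which algebraic sets arise.

The question grew out of work of Kempe \cite{Ke} and lectures of Thurston.
Kapovich and Millson \cite{KM} proved that for each compact real algebraic set $X$ there
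is a planar linkage whose positions form a finite disjoint union of copies of $X$; see
also \cite{JS1} and \cite{K1}. King \cite[Theorem 1.1]{K} proved this in $\R^n$ for every
$n\ge2$, with $2^b$ copies for some $b$ depending on $X$, each analytically isomorphic to
$X$. He obtained a single copy by allowing flexible cables as well as rods.
With rods alone, a single copy was known in special cases, such as closed orientable
surfaces \cite{JS2}. Later refinements of Kempe's theorem \cite{A}, \cite{ADD} control
complexity and crossings, and work with finite-to-one maps from the space of positions.
Kourganoff \cite[Chapter 1, Question 3]{Ko} asked whether one copy of every compact
manifold can be achieved, and recorded that this was open in the Euclidean plane.
We will show that the answer in Euclidean space is yes, for singular sets as well.

Here are the definitions. A \emph{linkage} $\ul$ in $\R^n$ is a finite simple graph with a
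positive length on each edge, together with a position in $\R^n$ for each of certain
\emph{fixed vertices}. These are the classical linkages of \cite{K}; we never use cables.
A \emph{realization} is a map $\varphi$ from the vertices to $\R^n$ which puts the fixed
vertices in their positions and the ends of each edge at the assigned distance.
The \emph{configuration space} $\conf(\ul)$ is the algebraic set of all realizations.

A map between real algebraic sets is \emph{regular} if its coordinates are quotients of
polynomials whose denominators have no zeros on the source. An \emph{isomorphism} is a
regular bijection with regular inverse. An \emph{analytic isomorphism} is a bijection which,
like its inverse, is locally the restriction of an analytic map.
For $d\le n$ we regard $\R^d$ as the span of the first $d$ standard basis vectors
$e_1,\ldots,e_d$ of $\R^n$. We identify $\R^2$ with $\C$, and $\T\subset\C$ is the unit circle.

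\begin{thm}\label{thm:1}
Let $n\ge2$ and let $X$ be a compact real algebraic set. Then there is a connected linkage
$\ul$ in $\R^n$, with exactly $\lfloor n/2\rfloor+2$ fixed vertices, so that $\conf(\ul)$ is
isomorphic to $X$.
\end{thm}

By \cite[Theorem 1.1]{K}, every configuration space is isomorphic to $X\times(\R^n)^k$ for
some compact algebraic set $X$. An isolated unfixed vertex contributes a factor $\R^n$.
Also, every closed smooth manifold is diffeomorphic to a nonsingular algebraic set, by the
Nash--Tognoli theorem \cite[Chapter 14]{BCR}. So Theorem \ref{thm:1} completes the classification.

\begin{cor}\label{cor:1}
Let $n\ge2$. Up to isomorphism, the configuration spaces of linkages in $\R^n$ are exactly
the sets $X\times(\R^n)^k$ with $X$ a compact real algebraic set and $k\ge0$.
Every closed smooth manifold is diffeomorphic to the configuration space of a linkage in $\R^n$.
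\end{cor}

For a general $X$, the construction in \cite[Theorem 1.6]{K} fixes $n+1$ vertices.
The number in Theorem \ref{thm:1} is the least possible.

\begin{thm}\label{thm:2}
Let $X_0\subset\R^2$ be the union of the figure eight $(x^2+y^2)^2=x^2-y^2$ and the point $(2,0)$.
If $n\ge2$ and a linkage $\ul$ in $\R^n$ has at most $\lfloor n/2\rfloor+1$ fixed vertices,
then $\conf(\ul)$ is not homeomorphic to $X_0$.
\end{thm}

King's theorem has a second clause: when $X\subset(\R^n)^k$, the covering $\conf(\ul)\to X$
can be taken to be the map which reads off the positions of $k$ vertices.
One would like a single copy here too, that is, a perfect drawing of $X$ in the language of
\cite{ADD}. This is impossible in general, and the optimal number of copies is two.

\begin{thm}\label{thm:3}
Let $n\ge2$.
\begin{enumerate}
\item For each compact algebraic set $X\subset(\R^n)^k$ there are a connected linkage $\ul$ in
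$\R^n$ and an analytic map $\alpha\colon X\times\{\pm1\}\to(\R^n)^m$ so that
$(x,f)\mapsto(x,\alpha(x,f))$ is an analytic isomorphism from $X\times\{\pm1\}$ onto $\conf(\ul)$.
\item Suppose $2^s\ge n$ and $N=2^s+1\le nk$, and let $X$ be the unit sphere of
$\R^N\subset(\R^n)^k$. There is no linkage $\ul$ in $\R^n$ with vertices $v_1,\ldots,v_k$ for which
$\varphi\mapsto(\varphi(v_1),\ldots,\varphi(v_k))$ maps $\conf(\ul)$ onto $X$ with all fibers
finite of odd cardinality.
\end{enumerate}
\end{thm}

For example, the round sphere $S^2\subset\R^3\subset(\R^2)^2$ is isomorphic to the configuration
space of a planar linkage, but no two vertices of a planar linkage trace it exactly once.

Kapovich and Millson work mainly with \emph{based} planar linkages. These have exactly two fixed
vertices, which are joined by an edge and lie on the real axis. Then $\conf(\ul)$ is the
\emph{moduli space} of shapes of the linkage up to orientation preserving isometry.
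Complex conjugation acts on it, and its fixed points are the collinear realizations.
As is remarked in \cite{KM}, this symmetry prevents some manifolds from being moduli spaces.
In the absence of collinear realizations it is the only obstruction.

\begin{thm}\label{thm:4}
Let $\tau$ be a smooth involution without fixed points on a closed smooth manifold $M$.
Then there are a connected based planar linkage $\ul$ and a diffeomorphism $M\to\conf(\ul)$ which
takes $\tau$ to complex conjugation. Thus a closed manifold is diffeomorphic to the moduli space of
a based planar linkage without collinear realizations if and only if it has a free smooth involution.
\end{thm}

We do not classify the moduli spaces which contain collinear realizations.
For $n\ge3$ the symmetry obstruction disappears; see Remark \ref{rem:moduli}.

\section{Systems of Unit Vectors}

The proofs in \cite{KM} and \cite{K} use linkages which compute a polynomial as the input ranges over
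an open subset of Euclidean space. A mod 2 degree argument shows that a compact linkage of this kind has
an even number of positions over a general input \cite{KM}, \cite{K1}.
We let the inputs range over a torus instead. Like Kempe, we then work with trigonometric polynomials.

Fix $1\le d\le n$. A \emph{system in $\R^n$ over $\R^d$} consists of finitely many unknown unit vectors
$w_1,\ldots,w_m\in\R^n$ and finitely many conditions
$$\Bigl|\,c+\sum_j a_jw_j\Bigr|=r,\qquad c\in\R^d,\quad a_j\in\R,\quad r\ge0 .$$
We call an expression $c+\sum a_jw_j$ of this kind a \emph{combination}. The solutions of a system $\us$
form an algebraic set $\Sol(\us)$. Taking $r=0$, we may impose linear equations.
Taking $r=\sqrt2$, we may require an unknown to be orthogonal to another unknown or to a given unit
vector of $\R^d$.

The next lemma turns systems into linkages. Its proof is a version of the rigidified parallelogram of \cite{KM}.

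\begin{lem}\label{lem:grid}
Let $\us$ be a system in $\R^n$ over $\R^d$ which has a solution, and let $h_1,\ldots,h_k$ be combinations.
There are a connected linkage $\ul$ with distinct vertices $v_1,\ldots,v_k$ and an isomorphism
$\Sol(\us)\to\conf(\ul)$ which places every vertex at a combination, and places $v_i$ at $h_i$.
The linkage has exactly $d+1$ fixed vertices, at $0,e_1,\ldots,e_d$, and the first is joined by an edge to
each of the others.
\end{lem}

\begin{proof}
For each $i$ add an unknown $w_i'$ and the equation $w_i'=e_1$, and replace $h_i$ by $h_i+w_i'-e_1$.
The $h_i$ now have distinct coefficient vectors. Replace each equation $h=0$ by the equivalent conditions
$|h+e_1|=|h-e_1|=1$, so that $r>0$ in every condition. Let $w_1,\ldots,w_m$ be the unknowns and put
$w_{m+i}=e_i$ for $1\le i\le d$. Every combination is now of the form $\sum_{j=1}^{m+d}a_jw_j$.

Choose a finite set $A\subset\R$ which contains $0,1,2$ and all the coefficients in use.
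Take $A^{m+d}$ as the set of vertices. If two vertices $a,a'$ differ only in the $j$-th coordinate, join
them by an edge of length $|a_j-a_j'|$. Consider a realization $\varphi$ of this grid.
On a row in direction $j$ all pairwise distances are those of points on a line, so there
$\varphi(a)=p+a_jw$ for some point $p$ and unit vector $w$. Take a second row in direction $j$, differing from
the first in one other coordinate, on which $\varphi(a)=p'+a_jw'$. The quadratic polynomial
$|p-p'+s(w-w')|^2$ takes the same value at $s=0,1,2$, so $w=w'$.
Hence all rows in direction $j$ have the same unit vector $w_j$, and $\varphi(a)=\varphi(0)+\sum a_jw_j$.
Conversely, any unit vectors $w_j$ give a realization by this formula.

Fix the vertex $0$ at $0$, and for $1\le i\le d$ fix the $(m+i)$-th standard basis vector of $A^{m+d}$ at $e_i$.
For each condition $|\sum a_jw_j|=r$, join $a$ to $0$ by an edge of length $r$.
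Since $\us$ has a solution, $a\ne0$, and if this edge is already present then it already has length $r$.
Let $v_i$ be the coefficient vector of $h_i$.
\end{proof}

The work lies in the following two theorems, proved in Sections \ref{sec:planar} and \ref{sec:flat}.
For $u\in\T^m$ we write $\bar u$ and $u^8$ for the coordinatewise conjugate and eighth power, and
$u^\alpha=\prod u_j^{\alpha_j}$ for $\alpha\in\Z^m$.

\begin{thm}\label{thm:torus}
Let $Y\subset\T^m$ be an algebraic set which is invariant under $u\mapsto\bar u$ and on which $u\mapsto u^8$ is
injective. Then there is a system $\us$ in $\R^2$ over $\R^1$ so that $m$ of its unknowns give an isomorphism
$\Sol(\us)\to Y$.
\end{thm}

\begin{thm}\label{thm:flat}
Suppose $2\le d\le n<2d$. There is a system $\us$ in $\R^n$ over $\R^d$ with an unknown $w$ which gives an
isomorphism from $\Sol(\us)$ onto $\T\subset\R^2\subset\R^n$. In every solution all the unknowns lie in $\R^d$.
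If $d\ge3$, then for each $i\le d$ the vector $(\re w)e_i$ agrees on $\Sol(\us)$ with a combination.
\end{thm}

\section{Constructing Planar Systems}\label{sec:planar}

\subsection{Chains of quadrilaterals}

For $0<t<1$ let
$$J_t(r)=\frac{t-r}{1-tr}.$$
This is a regular bijection from $\T$ to $\T$. For $a,b\in\T$ we have
\begin{equation}\label{eqn:J}
J_t(a)=-b\quad\text{if and only if}\quad t(1-ab)=a-b .
\end{equation}

Given $z,z'\in\T$, put $r=z'/z$ and consider the equation $y-ty'=tz-z'$ in unknowns $y,y'\in\T$.
It describes a closed quadrilateral with sides $1,t,1,t$. Its solutions are
\begin{equation}\label{eqn:step}
(y/z,\ y'/z')=(J_t(r),\ J_t(r))\qquad\text{and}\qquad (y/z,\ y'/z')=(-r,\ -\bar r).
\end{equation}
Indeed, both are solutions. Any solution is determined by $y$, which lies on $\T$ and on the circle of radius
$t$ about $tz-z'$. If $r\ne\pm1$, the two listed values of $y$ are distinct by (\ref{eqn:J}), so there are no others.
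If $r=\pm1$, the circles are tangent and there is only one solution.

The first solution is Kempe's contraparallelogram and the second is a parallelogram.
Abbott \cite{A} excludes the second by a brace whose extra joint has two positions.
We cannot afford such a joint. We will let both solutions occur, and couple several quadrilaterals together.

A \emph{chain} on $z_0,\ldots,z_p\in\T$ is a choice, for each $t\in\{1/2,1/3,1/10\}$, of $y_0,\ldots,y_p\in\T$ so that
\begin{equation}\label{eqn:chain}
y_j-ty_{j+1}=tz_j-z_{j+1},\qquad 0\le j<p .
\end{equation}
The $y_j$ depend on $t$, although we leave this out of the notation.

\begin{lem}\label{lem:chain}
\begin{enumerate}
\item If $p\ge2$ and $z_j=z_0r^j$, there is exactly one chain on $z_0,\ldots,z_p$, namely $y_j=J_t(r)z_j$.
\item If there is a chain on $z_0,z_1,z_2$, then $z_0z_2=z_1^2$ or $z_2=z_0$.
\item If there is a chain on $z_0,z_1,z_2,z_3$, then $z_0z_3=z_1z_2$.
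\end{enumerate}
\end{lem}

\begin{proof}
Put $r_j=z_{j+1}/z_j$ and $g_j=y_j/z_j$. By (\ref{eqn:step}), for each $t$,
\begin{equation}\label{eqn:g}
g_1\in\{J_t(r_0),-\bar r_0\}\cap\{J_t(r_1),-r_1\}.
\end{equation}

In part 1 the given formula is a chain. In any chain, if $g_1\ne J_t(r)$, then (\ref{eqn:g}) gives $r=\pm1$ and
$g_1=-r$. But then $-r=J_t(r)$. So $g_1=J_t(r)$, and (\ref{eqn:chain}) determines the other $y_j$ from $y_1$.

Part 2 says that $r_1\in\{r_0,\bar r_0\}$. Suppose not. By (\ref{eqn:g}), for each $t$ we have $J_t(r_0)=-r_1$ or
$J_t(r_1)=-\bar r_0$. One of these equations holds for two values of $t$.
If (\ref{eqn:J}) holds for two values of $t$ then $a=b=\pm1$. So $r_0=r_1=\pm1$, a contradiction.

Part 3 says that $r_0=r_2$. By part 2, both belong to $\{r_1,\bar r_1\}$. If they differ, then $r_1$ is not real, one of
them is $r_1$, and the other is $\bar r_1$. Part 1, applied to the three consecutive terms with ratio $r_1$, gives
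$g_1=g_2=J_t(r_1)$. Now (\ref{eqn:step}), applied to the step with ratio $\bar r_1$, shows that $J_t(r_1)$ is one of
$J_t(\bar r_1)$, $-r_1$, $-\bar r_1$. By the injectivity of $J_t$ and (\ref{eqn:J}), each of these forces $r_1$ to be real.
\end{proof}

\subsection{From progressions to monomials}

The identity in part 3 is weaker than $z_0z_2=z_1^2$. But if it holds on all progressions in a lattice, it gives us
multiplication by eighth powers. By a \emph{box} we mean a set $\{-b,\ldots,b\}^m\subset\Z^m$, and by a
\emph{progression} we mean four points $\gamma,\gamma+\delta,\gamma+2\delta,\gamma+3\delta$ with $\delta\ne0$.

\begin{lem}\label{lem:ring}
Given $\alpha,\beta\in\Z^m$, every sufficiently large box $B$ has the following property.
Suppose $z_\gamma\in\T$ for $\gamma\in B$, $z_0=1$, and
\begin{equation}\label{eqn:four}
z_\gamma z_{\gamma+3\delta}=z_{\gamma+\delta}z_{\gamma+2\delta}
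\end{equation}
for all progressions in $B$. Then $z_{\alpha+8\beta}=z_\alpha\chi^\beta$, where $\chi=(z_{8e_1},\ldots,z_{8e_m})$.
\end{lem}

\begin{proof}
In $\Z[x_1^{\pm1},\ldots,x_m^{\pm1}]$ let $I$ be the ideal generated by the elements $(p-1)(p^2-1)$, where $p$ runs over
the monomials $x^\delta$. Let $p,q$ be monomials, put $a=p^2-1$ and $b=q^2-1$, and compute modulo $I$.
We have $pa=a$ and $qb=b$, so $a^2=b^2=0$. Apply the same two facts to the monomial $pq$, for which
$(pq)^2-1=a+b+ab$. This gives
$$(q-1)a+(p-1)b=0\qquad\text{and}\qquad 2ab=0 .$$
Multiplying the first equation by $2(p+1)$ gives $4(q-1)a=0$. Since $p^8-1=(1+a)^4-1=4a$, we conclude that
$(q-1)(p^8-1)\in I$.

Thus $x^{\alpha+8\beta}-x^\alpha\equiv x^{8\beta}-1$ for all $\alpha$ and $\beta$. In particular
$\beta\mapsto x^{8\beta}-1$ is additive modulo $I$. Hence
\begin{equation}\label{eqn:ideal}
x^{\alpha+8\beta}-x^\alpha-\sum_j\beta_j(x^{8e_j}-1)\in I .
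\end{equation}
So this element is an integer combination of finitely many elements
$x^{\gamma+3\delta}-x^{\gamma+2\delta}-x^{\gamma+\delta}+x^\gamma$. Let $B$ contain all the exponents involved, and apply the
homomorphism $\sum n_\gamma x^\gamma\mapsto\prod z_\gamma^{n_\gamma}$ from the additive group spanned by
$\{x^\gamma\mid\gamma\in B\}$ to $\T$. By (\ref{eqn:four}) it takes the element (\ref{eqn:ideal}) to $1$.
\end{proof}

\subsection{A system for an algebraic subset of the torus}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Choose a Laurent polynomial $P$ which is nonnegative on $\T^m$ and has zero set $Y$ there.
Replacing $P(u)$ by $P(u)+P(u^{-1})$, we may assume that its coefficients are real.
Let $G=\{\zeta\in\T^m\mid\zeta^8=(1,\ldots,1)\}$, and let $Q(u)$ be the product of the $P(\zeta u)$ over all
$\zeta\in G$ other than the identity. A $G$-invariant Laurent polynomial is a Laurent polynomial in $u^8$.
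So we may define $D$, and $Q_\alpha$ for $\alpha\in B_1=\{-1,0,1\}^m$, by
$$D(u^8)=\prod_{\zeta\in G}P(\zeta u),\qquad Q_\alpha(u^8)=\sum_{\zeta\in G}(\zeta u)^\alpha\,Q(\zeta u).$$
These have real coefficients, since $G$ is invariant under conjugation.

Let $y\in Y$ and let $\zeta\in G$ be different from the identity. By hypothesis $\zeta y\notin Y$, so $Q(y)\ne0$.
On the other hand $Q(\zeta y)=0$, since $P(y)$ is one of its factors. Therefore
\begin{equation}\label{eqn:trace}
Q_\alpha(y^8)=y^\alpha Q(y),\qquad Q_0(y^8)=Q(y)\ne0 .
\end{equation}
It follows that the real Laurent polynomials
\begin{equation}\label{eqn:rels}
D(u^8)\qquad\text{and}\qquad u^\alpha Q_0(u^8)-Q_\alpha(u^8),\quad\alpha\in B_1,
\end{equation}
vanish on $Y$. Choose a box $B$ so large that Lemma \ref{lem:ring} applies to every pair $(\alpha,\beta)$ with
$\alpha\in B_1$ and $u^\beta$ a monomial of $D$ or of one of the $Q_{\alpha'}$.

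Form $\us$ as follows. Take an unknown $z_\gamma$ for each nonzero $\gamma\in B$, and let $z_0$ be the constant $1$.
For each progression in $B$, add the unknowns and equations of a chain on
$z_\gamma,z_{\gamma+\delta},z_{\gamma+2\delta},z_{\gamma+3\delta}$. Finally, in each polynomial (\ref{eqn:rels}) replace every
monomial $u^\gamma$ by $z_\gamma$, and set the result equal to $0$. All of these are linear equations with real
coefficients, so $\us$ is a system over $\R^1$.

Each $y\in Y$ gives a solution, with $z_\gamma=y^\gamma$ and with the chains of Lemma \ref{lem:chain}(1).
This solution is a regular function of $y$, and $y=(z_{e_1},\ldots,z_{e_m})$.
It remains to show that there are no other solutions.

Take any solution. By Lemma \ref{lem:chain}(3) it satisfies (\ref{eqn:four}). By Lemma \ref{lem:ring}, the equations
coming from (\ref{eqn:rels}) say that
$$D(\chi)=0\qquad\text{and}\qquad z_\alpha Q_0(\chi)=Q_\alpha(\chi),\quad\alpha\in B_1 .$$
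The first equation gives $\chi=y^8$ for some $y\in Y$. Then (\ref{eqn:trace}) gives $z_\alpha=y^\alpha$ for all
$\alpha\in B_1$. By (\ref{eqn:four}), three consecutive terms of a progression determine the fourth.
Moving outward in one coordinate direction at a time, we get $z_\gamma=y^\gamma$ for all $\gamma\in B$.
The chains are now determined by Lemma \ref{lem:chain}(1).
\end{proof}

\subsection{Putting an algebraic set in a torus}

Let
$$\kappa(s)=\frac{1+is}{1-is}.$$
This is an automorphism of $\C\PP^1$ which takes $\R\PP^1$ onto $\T$. On $\T-\{-1\}$ its inverse is
$u\mapsto\im u/(1+\re u)$. Applying $\kappa$ to the coordinates of a compact algebraic set need not give an algebraic
subset of the torus, because the Zariski closure may have real points at infinity. Two well known kinds of
argument get around this.

\begin{lem}\label{lem:sphere}
Every compact real algebraic set $X$ is isomorphic to an algebraic subset of a round sphere.
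\end{lem}

\begin{proof}
Schm\"udgen's theorem \cite{S} implies that a polynomial which is strictly positive on a compact real algebraic set
agrees on that set with a sum of squares of polynomials. So for large $R$ we have $R^2-|x|^2=\sum s_j(x)^2$ on $X$.
Take the graph of $(s_j)$ over $X$.
\end{proof}

\begin{lem}\label{lem:embed}
Every compact real algebraic set $X$ has an isomorphism $F$ onto an algebraic subset of some $\T^m$, so that all
coordinates of $F$ have arguments in $(0,\pi/8)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:sphere} and a translation, we may assume that $X\subset(0,\infty)^a$ and that $X$ lies on a sphere.
Let $V\subset\C\PP^a$ be the Zariski closure of $X$. A sphere has no real points at infinity, so the set of real points
of $V$ is $X$. Let $V^0\subset V$ be the set where none of the homogeneous coordinates $x_0,\ldots,x_a$ vanishes.
It contains $X$. For $\epsilon>0$ define
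$$F\colon V^0\to(\C\PP^1)^m,\qquad F(x)=\bigl(\kappa(\epsilon x_j/x_l)\bigr)_{0\le j,l\le a}.$$
If $\epsilon$ is small, the arguments on $X$ are as required. The coordinates with $l=0$ show that $F|_X$ has a regular inverse.

The set $F(V^0)$ is constructible, so its closure $W$ in the usual topology is a complex algebraic set.
We claim that $W\cap\T^m=F(X)$, which will show that $F(X)$ is algebraic. Let $u\in W\cap\T^m$.
Then $u=\lim F(x^{(\nu)})$ with $x^{(\nu)}\in V^0$, and we may assume that $x^{(\nu)}$ converges to some $x\in V$.
Choose $l$ with $x_l\ne0$. Then $\kappa(\epsilon x_j/x_l)=u_{jl}\in\T$ for all $j$, so all the ratios $x_j/x_l$ are real.
Hence $x\in X$ and $u=F(x)$.
\end{proof}

\begin{prop}\label{prop:plane}
Let $X$ be a compact real algebraic set and let $f_1,\ldots,f_k\colon X\to\T$ be regular maps.
There are a system $\us$ in $\R^2$ over $\R^2$ and an isomorphism $X\to\Sol(\us)$ which has $f_1,\ldots,f_k$ among its coordinates.
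\end{prop}

\begin{proof}
With $F$ as in Lemma \ref{lem:embed}, let
$$Y_1=\{\,(F(x),f_1(x),\ldots,f_k(x),i)\mid x\in X\,\},\qquad Y=Y_1\cup\overline{Y_1},$$
where the bar is conjugation and $i=\sqrt{-1}$. The set $Y_1$ is the graph of a regular map over $F(X)$, so it is
algebraic and isomorphic to $X$. A point of $Y$ is determined by its first $m$ coordinates, and these have arguments in
$(-\pi/8,\pi/8)$. So $u\mapsto u^8$ is injective on $Y$. Take the system for $Y$ given by Theorem \ref{thm:torus}, and add
the equation which says that the last coordinate of $Y$ equals $i$.
\end{proof}

\section{Keeping a Vector in the Plane}\label{sec:flat}

In this section we prove Theorem \ref{thm:flat}. If $d=n=2$, one unknown and no conditions will do.
The remaining cases are $d\ge3$, and $d=2$, $n=3$. The difficulty is that the constants lie in $\R^d$, so we cannot
simply ask for an unknown to be orthogonal to $e_{d+1},\ldots,e_n$.

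\subsection{The case $d\ge3$}

Below, $i,j,l$ denote distinct indices in $\{1,\ldots,d\}$. Let $\mathcal P$ be the set of all pairs $(v,\pm e_l)$ and
$(\pm e_l,v)$, where $v=e_i$ or $v=(e_i+e_j)/\sqrt2$. These are orthonormal pairs, and they span $\R^d\oplus\R^d$.
Take an unknown $w(v,v')$ for each $(v,v')\in\mathcal P$. Require these unknowns to satisfy all the linear relations
satisfied by the elements of $\mathcal P$. Also require $w(v,v')$ to be orthogonal to the orthogonal complement of
$\{v,v'\}$ in $\R^d$. This takes finitely many conditions.

If $c^2+s^2=1$, then $w(v,v')=cv+sv'$ is a solution. Conversely, take any solution. The linear relations give linear maps
$C,S\colon\R^d\to\R^n$ with $w(v,v')=Cv+Sv'$. Write $C=C'+C''$, where $C'$ takes values in $\R^d$ and $C''$ takes values in
its orthogonal complement.

Let $v$ be $e_i$, $e_j$ or $(e_i+e_j)/\sqrt2$. Then $Cv$ is the average of the two vectors $w(v,\pm e_l)$, so $C'v$ lies in
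the span of $v$ and $e_l$. Taking $v=e_i$ shows that the $(j,i)$ entry of $C'$ is zero, for all $j\ne i$.
Taking $v=(e_i+e_j)/\sqrt2$ then shows that the diagonal entries are equal. So $C'$ is multiplication by a scalar $c$.

Both vectors $Cv\pm Se_l$ have length $1$, so $|Cv|^2=1-|Se_l|^2$ for all three choices of $v$.
Hence $|Ce_i|=|Ce_j|$ and $Ce_i\perp Ce_j$, so $C^TC$ is a scalar matrix. Then $(C'')^TC''$ is also a scalar matrix.
But $C''$ has rank at most $n-d<d$, so $C''=0$. In the same way $S$ is multiplication by a scalar $s$.

So the solutions are exactly those given above. Take $w=w(e_1,e_2)=ce_1+se_2$. The vector $(\re w)e_i$ is the average of
the two unknowns $w(e_i,\pm e_l)$.

\subsection{The case $d=2$, $n=3$}

A \emph{frame} is a vector $\xi=a-ia'\in\C^3$ where $a,a'\in\R^3$ are orthonormal. An unknown frame is a pair of unknowns
required to be orthogonal. If $\xi$ is a frame, so is $z\xi$ for each $z\in\T$. Let $\xi_0=e_1-ie_2$.
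The real part of $z\xi_0$ is the vector $z\in\R^2$. A complex linear equation among $\xi_0$ and unknown frames amounts to two
linear equations of a system over $\R^2$.

Let $\xi\cdot\eta=\sum\xi_j\eta_j$, without conjugation, so $\xi\cdot\xi=0$ for every frame. Put
$\rho(\xi,\eta)=|\xi\cdot\eta|^{1/2}$. If $\nu(\xi)=a\times a'$ is the unit normal of a frame, then
$$|\xi\cdot\eta|=1-\langle\nu(\xi),\nu(\eta)\rangle=\tfrac12|\nu(\xi)-\nu(\eta)|^2 .$$
To check this, multiply $\xi$ and $\eta$ by elements of $\T$ so that they have the same real part, which is possible because
two planes in $\R^3$ meet in a line. So $\rho$ satisfies the triangle inequality, and $\rho(\xi,\eta)=0$ if and only if
$\eta\in\T\xi$.

\begin{lem}\label{lem:frame}
Suppose $0<t<1$ and $\eta,\eta',\xi,\xi'$ are frames with $\eta-t\eta'=t\xi-\xi'$. Then $\eta\cdot\xi=\eta'\cdot\xi'$, and
$$\rho(\eta',\xi)\le\frac{2}{1-t}\,\rho(\xi,\xi'),\qquad
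|\eta\cdot\xi+\xi\cdot\xi'|\le\frac{4t}{(1-t)^2}\,|\xi\cdot\xi'| .$$
\end{lem}

\begin{proof}
Squaring $\eta-t\xi=t\eta'-\xi'$ gives $\eta\cdot\xi=\eta'\cdot\xi'$. Squaring $\eta+\xi'=t(\eta'+\xi)$ gives
$\rho(\eta,\xi')=t\rho(\eta',\xi)$. Therefore
$$\rho(\eta',\xi)\le\rho(\eta',\xi')+\rho(\xi,\xi')=\rho(\eta,\xi)+\rho(\xi,\xi')\le t\rho(\eta',\xi)+2\rho(\xi,\xi'),$$
which is the first inequality. Taking the product of the given equation with $\xi$ gives
$\eta\cdot\xi+\xi\cdot\xi'=t\,\eta'\cdot\xi$, and the second inequality follows.
\end{proof}

A chain of frames is defined by (\ref{eqn:chain}), with frames in place of elements of $\T$.
Our system consists of two unknown frames $\xi_1,\xi_2$, a chain of unknown frames on $\xi_0,\xi_1,\xi_2$, and another on
$\xi_0,i\xi_1,-\xi_2$. We let $w$ be the real part of $\xi_1$.

Take a solution, and put $b_0=\xi_0\cdot\xi_1$, $b_1=\xi_1\cdot\xi_2$ and $b=\max(|b_0|,|b_1|)$.
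Let $\eta_0,\eta_1,\eta_2$ be the frames of the first chain for $t=1/10$. Then $4t/(1-t)^2=40/81$.
By Lemma \ref{lem:frame}, the number $\eta_0\cdot\xi_0=\eta_1\cdot\xi_1$ is within $40b/81$ of both $-b_0$ and $-b_1$.
So $|b_0-b_1|\le80b/81$. In the second chain $b_0$ and $b_1$ are replaced by $ib_0$ and $-ib_1$, so also
$|b_0+b_1|\le80b/81$. Thus
$$2b\le|b_0-b_1|+|b_0+b_1|\le160b/81,$$
and $b=0$. So $\xi_1=z_1\xi_0$ and $\xi_2=z_2\xi_0$ with $z_1,z_2\in\T$. By the first inequality of Lemma \ref{lem:frame} and
the chain equations, all the frames of both chains also lie in $\T\xi_0$.

We are left with ordinary chains on $1,z_1,z_2$ and on $1,iz_1,-z_2$. If $z_2\ne z_1^2$, then Lemma \ref{lem:chain}(2) gives both
$z_2=1$ and $-z_2=1$. So $z_2=z_1^2$. By Lemma \ref{lem:chain}(1), there is exactly one solution for each $w=z_1\in\T$, and it is a
regular function of $w$. This finishes the proof of Theorem \ref{thm:flat}.

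\section{Proofs of Theorems}

The empty set is the configuration space of any linkage which contains a triangle with sides $1,1,3$.
So we assume throughout that $X$ and $M$ are nonempty.

\begin{prop}\label{prop:space}
Suppose $2\le d\le n<2d$. Then Proposition \ref{prop:plane} holds with a system in $\R^n$ over $\R^d$, whose unknowns lie in $\R^d$
in every solution. If $d\ge3$, we may arrange that each $(\re f_l)e_i$, $i\le d$, is given by a combination.
\end{prop}

\begin{proof}
Take the system of Proposition \ref{prop:plane} and regard its unknowns as unit vectors in $\R^n$. For each of these unknowns add a
separate copy of the system of Theorem \ref{thm:flat}, with that unknown as $w$. The old unknowns are now confined to $\T$, and the new
ones are regular functions of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Apply Proposition \ref{prop:space} with $d=\lfloor n/2\rfloor+1$, and then Lemma \ref{lem:grid}.
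\end{proof}

\begin{rem}\label{rem:moduli}
All realizations of this linkage lie in $\R^d$, and $d<n$ if $n\ge3$. Join the $d+1$ fixed vertices in pairs by edges of the
appropriate lengths, and then unfix them. If $n\ge3$, each orbit of realizations of the new linkage under the orientation preserving
isometries of $\R^n$ contains exactly one realization of the old one. So for $n\ge3$, every compact real algebraic set is homeomorphic to
the moduli space of a connected linkage with no fixed vertices.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $d=\lfloor n/2\rfloor$. After an isometry, we may assume that the fixed vertices lie in $\R^d$. The map which is $1$ on $\R^d$ and $-1$
on its orthogonal complement induces a homeomorphism of $\conf(\ul)$. Every homeomorphism of $X_0$ fixes the isolated point and the node.
So if $\conf(\ul)$ is homeomorphic to $X_0$, there are realizations $\varphi$ and $\psi$ with values in $\R^d$ which lie in different
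components of $\conf(\ul)$.

Now use the leapfrog path of \cite{BC},
$$\varphi_\theta=\Bigl(\frac{\varphi+\psi}2+\cos\theta\,\frac{\varphi-\psi}2,\ \ \sin\theta\,\frac{\varphi-\psi}2\Bigr),
\qquad0\le\theta\le\pi,$$
which takes values in $\R^d\times\R^d\subset\R^n$. It does not move the fixed vertices. The squared distance between two vertices is an
affine function of $\cos\theta$, so it is constant if they are joined by an edge. Thus $\varphi_\theta$ is a path in $\conf(\ul)$ from
$\varphi$ to $\psi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}, part 1]
Let $x_1,\ldots,x_{nk}$ be the real coordinates on $(\R^n)^k$, and let $q(x)=\prod_j(1+x_j^2)$. Choose $R$ larger than the maximum of $q$ on
$X$, and put
$$\tilde X=\{\,(x,y)\in X\times\R\mid y^2+q(x)^2=R^2\,\}.$$
This is a compact algebraic set, and $(x,f)\mapsto(x,f\sqrt{R^2-q(x)^2})$ is an analytic isomorphism $X\times\{\pm1\}\to\tilde X$.

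Let $\mathcal A$ be the complex span of the regular maps $\tilde X\to\T$. It is a ring, and it is closed under conjugation.
It contains $q$, since $(q+iy)/R$ takes values in $\T$. It contains
$$\frac1{1+x_j^2}=\frac{1+\re\kappa(x_j)}2\qquad\text{and}\qquad\frac{x_j}{1+x_j^2}=\frac{\im\kappa(x_j)}2 .$$
So it contains
$$x_j=q\cdot\frac{x_j}{1+x_j^2}\cdot\prod_{l\ne j}\frac1{1+x_l^2}.$$
Absorbing phases into the maps, we may write any element of $\mathcal A$ as $\sum a_lf_l$ with $a_l$ real and $f_l\colon\tilde X\to\T$ regular.

Apply Proposition \ref{prop:space} to $\tilde X$ with $d=n$. If $n=2$, each of the $k$ components of $x\in\C^k$ belongs to $\mathcal A$, so with a
suitable list of maps $f_l$ it is a combination. If $n\ge3$, write $x_j=\sum a_lf_l=\sum a_l\re f_l$ for each $j$. With all these $f_l$ in the
list, each $x_je_i$ is a combination, and again so is each of the $k$ components of $x\in(\R^n)^k$.
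Lemma \ref{lem:grid} now gives an isomorphism $\tilde X\to\conf(\ul)$ which places $k$ distinct vertices at the components of $x$.
The positions of the remaining vertices define $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
By a theorem of Benedetti and Tognoli \cite{BT}, the closed manifold $M/\tau$ is diffeomorphic to a nonsingular algebraic set $Z\subset\R^a$ on
which every real vector bundle is isomorphic to the pullback of a tautological bundle by a regular map to a Grassmannian. Apply this to the line
bundle of the double cover $M\to M/\tau$. We get a regular map $g\colon Z\to\R\PP^{b-1}$ and an identification
$$M=\{\,(z,v)\mid z\in Z,\ v\in g(z),\ |v|=1\,\},\qquad\tau(z,v)=(z,-v).$$
By Lemma \ref{lem:sphere} we may assume that $Z$ lies on a sphere, so that it is Zariski closed in $\R\PP^a$. Then the graph of $g$ is Zariski
closed in $\R\PP^a\times\R\PP^{b-1}$. Hence the cone over its Segre image,
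$$K=\{\,(1,z)\otimes v\mid z\in Z,\ v\in g(z)\,\}\subset\R^m,\qquad m=(a+1)b,$$
is an algebraic set. The map $(z,v,\lambda)\mapsto\lambda(1,z)\otimes v$ is a diffeomorphism from $M\times(0,\infty)$ to $K-\{0\}$, and it takes
$\tau$ to $-1$.

For small $\epsilon>0$ let
$$\Sigma=\Bigl\{\,s\in\R^m\Bigm|\sum_j\frac{s_j^2}{1+s_j^2}=\epsilon\,\Bigr\}.$$
Each ray from $0$ meets $\Sigma$ exactly once, transversally, and $\Sigma=-\Sigma$. So $K\cap\Sigma$ is equivariantly diffeomorphic to $M$.
Let $Y\subset\T^m$ be the image of $K\cap\Sigma$ under $\kappa$ applied to each coordinate. The image of $\Sigma$ is the algebraic set
$\sum(1-\re u_j)=2\epsilon$, on which all coordinates have arguments in $(-\pi/8,\pi/8)$. On this set $\kappa^{-1}$ is regular.
So $Y$ is algebraic and isomorphic to $K\cap\Sigma$, and $u\mapsto u^8$ is injective on $Y$. Since $\kappa(-s)=\overline{\kappa(s)}$, the involution
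$\tau$ becomes conjugation.

Now apply Theorem \ref{thm:torus}, and Lemma \ref{lem:grid} with $d=1$. We get a connected based planar linkage and an isomorphism
$Y\to\conf(\ul)$. It commutes with conjugation, since combinations over $\R^1$ have real coefficients. The converse in the last sentence of the
theorem holds because the fixed points of conjugation are the collinear realizations.
\end{proof}

\section{When Is One Copy Impossible?}

It remains to prove part 2 of Theorem \ref{thm:3}. The obstruction comes from quadratic forms, and we use two standard theorems, both in \cite{L}.
\begin{itemize}
\item (Pfister.) If $N=2^s+1\ge3$, then in the function field over $\R$ of the projective quadric $x_1^2+\cdots+x_N^2=0$, the element $-1$ is not a
sum of fewer than $2^s$ squares.
\item (Springer.) A quadratic form with no nontrivial zero over a field of characteristic $0$ has none over any finite extension of odd degree.
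\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:3}, part 2]
Suppose there is such a linkage. Let $K$ be the function field of the sphere $X$ over $\R$. It is a rational function field, so it can be ordered.
Let $R$ be a real closure of $K$. The coordinate functions give a point $x\in X(K)\subset X(R)$.

The fibers of $\conf(\ul)\to X$ form a semialgebraic family of finite sets, so their cardinalities are bounded. The statement that they are all odd is
therefore first order, and it remains true over $R$ by the Tarski--Seidenberg principle \cite[Chapter 5]{BCR}. So the equations over $K$ which describe the
realizations lying over $x$ have an odd number of solutions in $R$. Each solution corresponds to a maximal ideal of the $K$-algebra defined by these
equations, together with a $K$-embedding of its residue field $E$ into $R$. The number of such embeddings of $E$ is congruent to $[E:K]$ modulo $2$.
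Hence there is a solution $\varphi$ with coordinates in a field $E$ of odd degree over $K$.

The projective closure $x_1^2+\cdots+x_N^2=x_0^2$ of $X$ is smooth, and its section $x_0=0$ is a smooth irreducible quadric. This divisor defines a discrete
valuation of $K$, trivial on $\R$, at which the affine coordinate $x_1$ has a pole. Its residue field is the field in Pfister's theorem. Since $n\le2^s$, the
form $y_1^2+\cdots+y_n^2$ has no nontrivial zero over that field.

The degree $[E:K]$ is the sum, over the extensions of this valuation to $E$, of the ramification index times the residue degree. So some extension $\omega$
has odd residue degree. By Springer's theorem, $y_1^2+\cdots+y_n^2$ has no nontrivial zero over the residue field of $\omega$.
It follows that if $w\in E^n$ and $\sum w_j^2=1$, then no $w_j$ has a pole at $\omega$. Otherwise we could divide $w$ by a coordinate of least valuation and
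reduce, and this would give a nontrivial zero.

The vertex $v_1$ is joined by a path to a fixed vertex, since $X$ is bounded. So $\varphi(v_1)$ is a real constant plus a real linear combination of vectors
$w\in E^n$ with $\sum w_j^2=1$, one for each edge of the path. Hence its first coordinate has no pole at $\omega$. But its first coordinate is $x_1$, a contradiction.
\end{proof}

\end{document}
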